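\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bcc}{\Lambda_{\mathrm{bcc}}}

\title[A local minimizer among all sphere coverings]{The body-centered cubic lattice is a local minimizer for density among all sphere coverings}
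\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The body-centered cubic lattice is conjectured to give the thinnest covering of three-dimensional space by equal balls. We settle the local form of this conjecture: no deformation of the lattice with distortion at most $1.19$, periodic or not, gives a thinner covering. Neither does any point set with a combinatorially equivalent Delaunay triangulation. In every dimension, we show that a locally optimal lattice covering with simplicial Delaunay cells is locally optimal among all coverings. This applies to all the lattices $A_n^*$, and to the optimal lattices in dimensions up to six.

We also show that every covering of $\R^3$ by equal balls has density greater than $1.4324$. This slightly improves the bound $1.43228\ldots$ of Coxeter, Few and Rogers.
\end{abstract}

\maketitle

\section{Introduction}

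Let $X\subset\R^n$ be locally finite. Its \emph{covering radius} $R(X)$ is the least $R$ such that the closed balls of radius $R$ centered at the points of $X$ cover $\R^n$. We only consider sets for which it is finite. Write $B(r)$ for the ball of radius $r$ about the origin. The \emph{covering density} of $X$ is
\[
\Theta(X):=\vol B(R(X))\cdot\delta(X),
\qquad\text{where}\quad
\delta(X):=\liminf_{r\to\infty}\frac{\#(X\cap B(r))}{\vol B(r)}.
\]
Let $\Theta_n$ be the minimum of $\Theta$ over the lattices in $\R^n$. A lattice $\Lambda$ is \emph{locally optimal among lattices} if $\Theta(A\Lambda)\ge\Theta(\Lambda)$ for all linear maps $A$ near the identity. It is \emph{generic} if all the cells of its Delaunay subdivision are simplices.

The lattices attaining $\Theta_n$ are known for $n\le6$. In each of these dimensions the optimal lattice is generic, and unique up to similarity. For $2\le n\le5$ it is $A_n^*$, by results of Kershner \cite{Kershner}, Bambah \cite{Bambah}, Delone and Ryshkov \cite{DelRys}, and Ryshkov and Baranovskii \cite{RysBar}. For $n=6$ it is Vallentin's lattice $L_6^c$ \cite{SchVal}, by a recent preprint of Garber \cite{Garber}. In every dimension $A_n^*$ is generic, and Gameckii \cite{Gameckii} and Bleicher \cite{Bleicher} proved that it is locally optimal among lattices.

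Much less is known about arbitrary point sets. Kershner's theorem includes them in the plane, but in $\R^3$ the problem is open. The candidate there is the body-centered cubic lattice
\[
\bcc:=2\Z^3\cup\big((1,1,1)+2\Z^3\big),
\]
which is similar to $A_3^*$. It has determinant $4$ and covering radius $\sqrt5/2$, and its Voronoi cell is the truncated octahedron.

\begin{conjecture}[see {\cite[Chapter 2]{ConSlo}}]
\label{conj:bcc}
Every $X\subset\R^3$ satisfies
\[
\Theta(X)\ge\Theta(\bcc)=\frac{5\sqrt5\,\pi}{24}=1.4635\ldots
\]
\end{conjecture}

This is the covering counterpart of Kepler's conjecture. The first place to look for a counterexample is near $\bcc$ itself, by moving its points independently of each other. For packings, Sch\"urmann \cite{Sch10,Sch13} proved that a lattice which is locally optimal among lattices is also locally optimal among periodic sets. We are not aware of a result of this kind for the covering given by $\bcc$. We prove one for all generic lattices, and we do not assume periodicity.

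A map $\varphi\colon\Lambda\to\R^n$ has \emph{distortion at most $D$} if, for some $m>0$,
\begin{equation}
\label{eq:distortion}
m\,|x-y|\le|\varphi(x)-\varphi(y)|\le Dm\,|x-y|
\qquad\text{for all }x,y\in\Lambda .
\end{equation}
For example, a linear map near the identity, followed by arbitrary uniformly small displacements of the points, has distortion close to $1$.

\begin{theorem}
\label{thm:main}
Let $\Lambda\subset\R^n$ be a generic lattice that is locally optimal among lattices. There is an $\varepsilon>0$ such that $\Theta(X)\ge\Theta(\Lambda)$ in both of the following cases:
\begin{enumerate}
\item[(a)] $X$ is the image of $\Lambda$ under a map of distortion at most $1+\varepsilon$;
\item[(b)] the Delaunay subdivision of $X$ is a triangulation that is isomorphic, as a simplicial complex, to that of $\Lambda$.
\end{enumerate}
In particular, this holds for $A_n^*$ in every dimension.
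\end{theorem}

In low dimensions we can exclude a neighborhood of all lattices at once.

\begin{corollary}
\label{coro:all}
Let $n\le6$. There is an $\varepsilon>0$ such that $\Theta(X)\ge\Theta_n$ whenever $X$ is the image of some lattice in $\R^n$ under a map of distortion at most $1+\varepsilon$.
\end{corollary}

\begin{proof}
Otherwise there are sets $X_k=\varphi_k(\Lambda_k)$ with $\Theta(X_k)<\Theta_n$, where $\varphi_k$ has distortion at most $D_k\to1$. Scale so that $R(\Lambda_k)=1$ and $m=1$ in \eqref{eq:distortion}. Then $\delta(X_k)\ge D_k^{-n}/\det\Lambda_k$. Let $c_k$ be a point at distance $1$ from $\Lambda_k$. Lemma~\ref{lem:isometry} below, applied to the sets $\Lambda_k-c_k$, gives $R(X_k)\ge1-o(1)$. Hence $\Theta(X_k)\ge(1-o(1))\,\Theta(\Lambda_k)$, and so $\Theta(\Lambda_k)\to\Theta_n$.

The successive minima of $\Lambda_k$ are at most $2R(\Lambda_k)=2$. Their product is at least $\det\Lambda_k$, which is bounded away from zero. By Mahler's compactness theorem we may assume that $\Lambda_k=A_k\Lambda$ for a lattice $\Lambda$ and linear maps $A_k\to I$. By continuity $\Theta(\Lambda)=\Theta_n$, so $\Lambda$ is optimal among lattices, and it is generic by the results quoted above. The distortion of $\varphi_k\circ A_k$ tends to $1$, which contradicts Theorem~\ref{thm:main}(a).
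\end{proof}

Section~\ref{sec:setting} reduces both parts of Theorem~\ref{thm:main} to a single statement, Theorem~\ref{thm:simplices}. We prove that statement in Section~\ref{sec:proof}, by averaging a deformation over its lattice translates.

In Section~\ref{sec:explicit} we return to $\bcc$, where both hypotheses can be made concrete.

\begin{theorem}
\label{thm:explicit}
The inequality of Conjecture~\ref{conj:bcc} holds in both of the following cases:
\begin{enumerate}
\item[(a)] $X$ is the image of $\bcc$ under a map of distortion at most $1.19$;
\item[(b)] all Voronoi cells of $X$ are combinatorially truncated octahedra, and four of them meet at each vertex.
\end{enumerate}
\end{theorem}

For instance, part (a) allows every point of $\bcc$ to be moved in any direction by up to $4\%$ of the minimum distance. Among periodic deformations the minimum is strict (Proposition~\ref{prop:strict}).

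We do not prove Conjecture~\ref{conj:bcc} itself. The best general lower bound that we know of is the one of Coxeter, Few and Rogers \cite{CFR} from 1959:
\[
\Theta(X)\ge\tau:=\frac{3\sqrt3}{2}\Big(3\arccos\frac13-\pi\Big)=1.43228\ldots
\]
In Section~\ref{sec:global} we improve it by a small explicit amount. Altogether, a counterexample to the conjecture:
\begin{itemize}
\item has density greater than $1.4324$;
\item is not an image of $\bcc$ with distortion at most $1.19$, nor of any lattice with distortion at most the $1+\varepsilon$ of Corollary~\ref{coro:all};
\item has a Voronoi cell that is not combinatorially a truncated octahedron, or a Voronoi vertex lying in more than four cells.
\end{itemize}

\section{Reformulating the problem}
\label{sec:setting}

For a finite family $S=(s_i)$ of points in $\R^n$, let $\rad(S)$ be the radius of the smallest ball containing it. For a probability vector $\alpha=(\alpha_i)$ put
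\[
\var_\alpha(S):=\sum_{i<j}\alpha_i\alpha_j\,|s_i-s_j|^2 .
\]
If $p=\sum_i\alpha_is_i$, then expanding the squares gives
\begin{equation}
\label{eq:steiner}
\sum_i\alpha_i\,|w-s_i|^2=|w-p|^2+\var_\alpha(S)
\qquad\text{for every }w\in\R^n .
\end{equation}
Taking $w$ to be the center of the smallest ball, we get $\var_\alpha(S)\le\rad(S)^2$. This center is a convex combination of points of $S$ on the boundary of the ball, and the coefficients of such a combination give equality. Hence
\begin{equation}
\label{eq:rad}
\rad(S)^2=\max_\alpha\var_\alpha(S).
\end{equation}

Let $\Lambda$ be a generic lattice and let $\mathcal D$ be its Delaunay triangulation. We identify each $n$-simplex $\sigma\in\mathcal D$ with its set of vertices. Every map $\varphi\colon\Lambda\to\R^n$ extends to a continuous map $\hat\varphi\colon\R^n\to\R^n$ that is affine on each simplex. We call $\varphi$ \emph{essential} if every continuous $G\colon\R^n\to\R^n$ with $\sup|G-\hat\varphi|<\infty$ is surjective.

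\begin{lemma}
\label{lem:essential}
If $\hat\varphi$ is a homeomorphism of $\R^n$, or if $\varphi$ has finite distortion, then $\varphi$ is essential.
\end{lemma}

\begin{proof}
Let $G$ be continuous with $|G-\hat\varphi|\le C$, and let $y\in\R^n$.

In the first case, $x\mapsto y+x-G(\hat\varphi^{-1}(x))$ maps the ball $y+B(C)$ to itself. By Brouwer's theorem it has a fixed point, so $y$ is a value of $G$.

In the second case, there are $m,C'>0$ with $|G(x)-G(x')|\ge m|x-x'|-C'$ for all $x,x'\in\R^n$. Suppose that $y$ is not a value of $G$. Then $x\mapsto G(x)-y$, as a map from the sphere $|x|=r$ to $\R^n\setminus\{0\}$, is null-homotopic. For large $r$, the two homotopies
\[
G(x)-(1-s)y-sG(0)\qquad\text{and}\qquad G(x)-G(-sx),\qquad 0\le s\le1,
\]
do not vanish on that sphere. Together they join our map to the odd map $G(x)-G(-x)$. By Borsuk's theorem \cite{Matousek}, an odd map $S^{n-1}\to\R^n\setminus\{0\}$ is not null-homotopic, a contradiction.
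\end{proof}

In particular, the image of $\Lambda$ under a map of finite distortion has finite covering radius. We also need the standard fact that almost isometric maps are locally close to isometries.

\begin{lemma}
\label{lem:isometry}
Let $S_k\subset\R^n$ have covering radius at most $1$. Suppose that the maps $\varphi_k\colon S_k\to\R^n$ satisfy $|x-y|\le|\varphi_k(x)-\varphi_k(y)|\le D_k|x-y|$, with $D_k\to1$. After composing the $\varphi_k$ with suitable isometries, we have
\[
\sup_{x\in S_k\cap B(r)}|\varphi_k(x)-x|\to0\qquad\text{for every }r\ge1,
\]
and $|\varphi_k(x)|\ge|x|-C$ for all $x\in S_k$, with $C$ independent of $k$.
\end{lemma}

\begin{proof}
Choose $a_{k,0},\dots,a_{k,n}\in S_k$ within distance $1$ of the vertices of a fixed large regular simplex. The Gram matrices of the vectors $a_{k,i}-a_{k,0}$ are bounded and have bounded inverses. The corresponding Gram matrices for the images differ from them by $o(1)$. We can therefore choose the isometries so that $\varphi_k(a_{k,i})-a_{k,i}\to0$.

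A point is recovered from its squared distances to $n+1$ affinely independent points by solving a linear system. Here these systems are uniformly invertible, which gives the first claim. The second follows from $|\varphi_k(x)-\varphi_k(a_{k,0})|\ge|x-a_{k,0}|$.
\end{proof}

The next statement is proved in Section~\ref{sec:proof}.

\begin{theorem}
\label{thm:simplices}
Let $\Lambda$ be generic and locally optimal among lattices. Let $\varphi\colon\Lambda\to X$ be an essential bijection such that
\begin{equation}
\label{eq:small}
\rad(\varphi(\sigma))\le R(X)\qquad\text{for all }\sigma\in\mathcal D .
\end{equation}
Then $\Theta(X)\ge\Theta(\Lambda)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (b), let $\varphi$ be the isomorphism. Then $\hat\varphi$ is a homeomorphism, so $\varphi$ is essential. The circumball of the Delaunay simplex $\varphi(\sigma)$ has no point of $X$ in its interior. Its radius is thus at most $R(X)$, and \eqref{eq:small} holds.

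For (a), by Lemma~\ref{lem:essential} it suffices to show that \eqref{eq:small} holds when the distortion is close enough to $1$. Suppose that it fails for maps $\varphi_k$ with distortion tending to $1$ and for simplices $\sigma_k$. There are finitely many simplices modulo $\Lambda$, so we may assume that all $\sigma_k$ equal one simplex $\sigma$. We scale and normalize the $\varphi_k$ as in Lemma~\ref{lem:isometry}.

The circumball of $\varphi_k(\sigma)$ converges to that of $\sigma$. Since $\Lambda$ is generic, the closed circumball of $\sigma$ contains no lattice points besides the vertices of $\sigma$. So, for large $k$, the circumball of $\varphi_k(\sigma)$ has no point of $\varphi_k(\Lambda)$ in its interior. Then $\rad(\varphi_k(\sigma))\le R(\varphi_k(\Lambda))$, a contradiction.
\end{proof}

\section{A proof of local optimality}
\label{sec:proof}

In this section $\Lambda$ is generic and locally optimal among lattices, and it is scaled so that $R(\Lambda)=1$. We begin with linear maps. The argument is the convexity argument of Barnes and Dickson \cite{BarDic}; see also \cite{SchVal}.

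\begin{lemma}
\label{lem:det}
Let $A$ be a linear map and let $\rho>0$. If $\rad(A\sigma)\le\rho$ for all $\sigma\in\mathcal D$, then $|\det A|\le\rho^n$.
\end{lemma}

\begin{proof}
We may assume that $\rho=1$. Suppose that $|\det A|>1$. For $0<s<1$ let
\[
A_s:=\big((1-s)I+sA^{\mathsf T}A\big)^{1/2}.
\]
Concavity of $\log\det$ gives $\det A_s\ge|\det A|^s>1$. For all $\sigma$ and $\alpha$, we have by \eqref{eq:rad} that
\[
\var_\alpha(A_s\sigma)=(1-s)\var_\alpha(\sigma)+s\var_\alpha(A\sigma)\le1 .
\]
Every point $p\in\R^n$ lies in some simplex $\conv(A_s\sigma)$. By \eqref{eq:steiner} with $w=p$, it is within distance $1$ of a vertex. Thus $R(A_s\Lambda)\le1$ and $\Theta(A_s\Lambda)<\Theta(\Lambda)$. For small $s$ this contradicts local optimality.
\end{proof}

For a fixed right-hand side, condition \eqref{eq:small} is convex in $\varphi$ and invariant under lattice translations. It is therefore preserved when we average translates of $\varphi$. An average over a large box is nearly affine near every point, so Lemma~\ref{lem:det} applies to it.

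\begin{proof}[Proof of Theorem~\ref{thm:simplices}]
Scale $X$ so that $R(X)=1$. Fix a basis $b_1,\dots,b_n$ of $\Lambda$. Fix also a set $\Sigma$ of representatives of the $n$-simplices of $\mathcal D$ modulo $\Lambda$, each with a vertex at the origin. Their volumes add up to $\det\Lambda$.

By \eqref{eq:small}, the ends of a Delaunay edge are mapped to points at distance at most $2$. The graph of $\mathcal D$ is connected and $\Lambda$-invariant. Hence, for each fixed $w\in\Lambda$,
\begin{equation}
\label{eq:bounded}
\sup_{z\in\Lambda}|\varphi(z+w)-\varphi(z)|<\infty .
\end{equation}

For a positive integer $L$ let $Q:=\{\sum_ik_ib_i: k_i\in\Z,\ 0\le k_i<L\}$, and define
\[
g(z):=\frac1{L^n}\sum_{q\in Q}\varphi(z+q),\qquad z\in\Lambda .
\]
In what follows, $C$ and all implied constants are independent of $L$ and $z$. The map $g$ has three properties.

\begin{enumerate}
\item[(i)] $\rad(g(\sigma))\le1$ for all $\sigma\in\mathcal D$. Indeed, each $\varphi(\sigma+q)$ lies in a unit ball, and $g(\sigma)$ lies in the unit ball about the average of the centers.

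\item[(ii)] $|g(z)-\varphi(z)|\le CL$. This follows from \eqref{eq:bounded} for $w=b_1,\dots,b_n$.

\item[(iii)] For fixed $u,w\in\Lambda$,
\[
g(z+u+w)-g(z+u)=g(z+w)-g(z)+O(1/L).
\]
The two differences are the averages of the bounded function $y\mapsto\varphi(y+w)-\varphi(y)$ over $z+u+Q$ and over $z+Q$. These two sets differ in only $O(L^{n-1})$ points.
\end{enumerate}

For $z\in\Lambda$ let $A_z$ be the linear map with $A_zb_i=g(z+b_i)-g(z)$. By \eqref{eq:bounded} these maps are uniformly bounded. Let $w$ be a vertex of a simplex in $\Sigma$. Walking from $0$ to $w$ in steps $\pm b_i$, and applying (iii) to each step, we get
\begin{equation}
\label{eq:affine}
g(z+w)=g(z)+A_zw+O(1/L).
\end{equation}
By (i) and \eqref{eq:affine}, $\rad(A_z\sigma)\le1+O(1/L)$ for all $\sigma\in\Sigma$, and hence for all $\sigma\in\mathcal D$. Lemma~\ref{lem:det} gives $|\det A_z|\le1+O(1/L)$. Using \eqref{eq:affine} once more,
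\begin{equation}
\label{eq:volume}
\sum_{\sigma\in\Sigma}\vol\conv g(z+\sigma)
=|\det A_z|\det\Lambda+O(1/L)\le\Big(1+\frac CL\Big)\det\Lambda .
\end{equation}

By (ii), $\hat g$ is at bounded distance from $\hat\varphi$. Since $\varphi$ is essential, the sets $\conv g(z+\sigma)$, for $z\in\Lambda$ and $\sigma\in\Sigma$, cover $\R^n$. If one of them meets $B(r)$, then $|g(z)|\le r+2$ by (i), and so $|\varphi(z)|\le r+2+CL$. As $\varphi$ is injective, \eqref{eq:volume} yields
\[
\vol B(r)\le\Big(1+\frac CL\Big)\det\Lambda\cdot\#\big(X\cap B(r+2+CL)\big).
\]
Letting first $r\to\infty$ and then $L\to\infty$, we obtain $\delta(X)\ge1/\det\Lambda=\delta(\Lambda)$. Both sets have covering radius $1$, so $\Theta(X)\ge\Theta(\Lambda)$.
\end{proof}

\begin{remark}
Averaging over translates is the usual way to see that a convex energy is minimized by homogeneous deformations. In the theory of elastic crystals this conclusion is called the Cauchy--Born rule; see, for example, \cite{FriThe}. The covering radius is not a convex function of the points, and neither is the circumradius of a simplex. This is why we work with $\rad$.
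\end{remark}

\section{An explicit neighborhood of the body-centered cubic lattice}
\label{sec:explicit}

Every Delaunay cell of $\bcc$ is equivalent, under an isometry preserving the lattice, to the tetrahedron
\[
\sigma_0=\{(0,0,0),\ (2,0,0),\ (1,1,1),\ (1,-1,1)\}.
\]
It has two opposite edges of length $2$ and four edges of length $\sqrt3$. Its circumcenter $c=(1,0,\frac12)$ is also its centroid, and its squared circumradius is $\frac54$. The isometries preserving both $\bcc$ and $\sigma_0$ act transitively on the vertices of $\sigma_0$.

\subsection{Maps of distortion at most $1.19$}

\begin{lemma}
\label{lem:gap}
Let $v_1,\dots,v_4$ be the vertices of $\sigma_0$ and let $\alpha$ be a probability vector. If $w\in\bcc$ is different from every $v_i$ with $\alpha_i>0$, then
\[
\sum_i\alpha_i\,|w-v_i|^2\ge2.84\,\var_\alpha(\sigma_0).
\]
\end{lemma}

\begin{proof}
Let $p=\sum_i\alpha_iv_i$ and $t=1.84$. Applying \eqref{eq:steiner} at the point $c$ gives $\var_\alpha(\sigma_0)=\frac54-|p-c|^2$. Applying it at $w$, we see that the claim is equivalent to
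\[
\Phi_w(p):=|w-p|^2+t\,|p-c|^2\ge\tfrac54t=2.3 .
\]
Recall that the minimum of $|a-p|^2+t|p-b|^2$ over $p$ is $\frac t{1+t}|a-b|^2$. It is attained at $p=\frac{a+tb}{1+t}$.

Apart from the vertices of $\sigma_0$, there are four lattice points at squared distance $\frac{13}4$ from $c$, namely $(0,0,2)$, $(2,0,2)$ and $(1,\pm1,-1)$. They are the mirror images of the vertices in the opposite facets. All other lattice points are at squared distance at least $\frac{21}4$, and for them
\[
\Phi_w(p)\ge\frac t{1+t}\cdot\frac{21}4>3 .
\]
By symmetry, it remains to treat the vertex $v=(1,-1,1)$ and its mirror image $v'=(1,1,-1)$ in the plane $\Pi=\{x_2=x_3\}$ of the opposite facet.

If $w=v$, then $p\in\Pi$ by hypothesis. The squared distances of $v$ and $c$ from $\Pi$ are $2$ and $\frac18$. Their projections $(1,0,0)$ and $(1,\frac14,\frac14)$ are at squared distance $\frac18$. So, on all of $\Pi$,
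\[
\Phi_v\ge2+\frac t8+\frac t{8(1+t)}>2.31 .
\]

If $w=v'$, we use that $p$ lies in the half-space $x_3\ge x_2$. The minimizer $\frac{v'+tc}{1+t}$ of the convex function $\Phi_{v'}$ lies outside this half-space, because $t<4$. Hence the minimum over the half-space is attained on $\Pi$, where $\Phi_{v'}=\Phi_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(a)]
Let $X=\varphi(\bcc)$, where $\varphi$ satisfies \eqref{eq:distortion} with $m=1$ and $D=1.19$. Note that $D^2<1.42$. By Lemma~\ref{lem:essential} and Theorem~\ref{thm:simplices} we only need to check \eqref{eq:small}, and by symmetry we may take $\sigma=\sigma_0$.

Let $q$ and $\rho$ be the center and the radius of the smallest ball containing $\varphi(\sigma_0)$. Write $q=\sum_i\alpha_i\varphi(v_i)$, where $|\varphi(v_i)-q|=\rho$ whenever $\alpha_i>0$. Then
\[
\rho^2=\var_\alpha(\varphi(\sigma_0))\le1.42\,\var_\alpha(\sigma_0).
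\]
For every other lattice point $w$, identity \eqref{eq:steiner} and Lemma~\ref{lem:gap} give
\[
|\varphi(w)-q|^2=\sum_i\alpha_i|\varphi(w)-\varphi(v_i)|^2-\rho^2
\ge2.84\,\var_\alpha(\sigma_0)-\rho^2\ge\rho^2 .
\]
So $q$ is at distance $\rho$ from $X$, and $R(X)\ge\rho$.
\end{proof}

\subsection{Tilings by truncated octahedra}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}(b)]
Since four Voronoi cells meet at each vertex, the Delaunay subdivision $\mathcal T$ of $X$ is a triangulation. By Theorem~\ref{thm:main}(b) it suffices to show that it is isomorphic to the Delaunay triangulation $\mathcal D$ of $\bcc$.

Call an edge of $\mathcal T$ \emph{long} if the dual Voronoi face is a quadrilateral. Each vertex of a truncated octahedron lies on exactly one quadrilateral. So each vertex of a tetrahedron of $\mathcal T$ lies on exactly one long edge of that tetrahedron. Hence every tetrahedron has two long edges, and they are opposite.

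Define a new piecewise Euclidean metric on $\R^3$ by giving length $2$ to the long edges and length $\sqrt3$ to the others. Every tetrahedron becomes isometric to $\sigma_0$. The star of each vertex is isomorphic to a vertex star of $\mathcal D$, since both are dual to truncated octahedra. The isomorphism preserves the lengths of the edges at the central vertex. It then preserves all edge lengths, because opposite edges of a tetrahedron have equal length. The new metric is therefore flat.

This metric is also complete, since every point is the center of a Euclidean ball of a fixed radius. A complete, simply connected, flat $3$-manifold is isometric to Euclidean space. We thus obtain a triangulation of Euclidean space, isomorphic to $\mathcal T$, by tetrahedra congruent to $\sigma_0$. We may assume that it contains $\sigma_0$.

The edge lengths of a facet determine the three remaining lengths of a tetrahedron. Hence adjacent tetrahedra are mirror images in their common facet. The same is true in $\mathcal D$, so the two triangulations coincide.
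\end{proof}

\subsection{Strictness for periodic deformations}

A \emph{periodic deformation} of $\bcc$ is an injective map $\varphi(x)=Ax+u(x)$, where $A$ is an invertible linear map and $u$ is invariant under a sublattice $\Lambda'$ of finite index. For such maps, the classical method of moments of inertia (see \cite{SchVal}) gives a remainder term. We write $\var$ for $\var_\alpha$ with $\alpha=(\frac14,\frac14,\frac14,\frac14)$, and $\E_\sigma$ for the average over the Delaunay tetrahedra modulo $\Lambda'$.

\begin{proposition}
\label{prop:strict}
Let $\varphi=A+u$ be a periodic deformation of distortion at most $1.19$, scaled so that $|\det A|=1$. Then $X=\varphi(\bcc)$ satisfies
\[
\left(\frac{\Theta(X)}{\Theta(\bcc)}\right)^{2/3}
\ge\frac13\tr(A^{\mathsf T}A)+\frac45\,\E_\sigma\var(u(\sigma)).
\]
In particular, $\Theta(X)=\Theta(\bcc)$ only if $\varphi$ is an isometry.
\end{proposition}

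\begin{proof}
Since $\delta(X)=\delta(\bcc)$, the left-hand side equals $\frac45R(X)^2$. We have shown above that \eqref{eq:small} holds, so $R(X)^2\ge\E_\sigma\var(\varphi(\sigma))$.

For each lattice vector $e$, the differences $u(z+e)-u(z)$ add up to zero over $z\in\bcc/\Lambda'$. The mixed terms therefore cancel, and
\[
\E_\sigma\var(\varphi(\sigma))=\E_\sigma\var(A\sigma)+\E_\sigma\var(u(\sigma)).
\]
The average of the covariance matrices of the tetrahedra has trace $\frac54$. It is invariant under the symmetries of the cube, so it equals $\frac5{12}I$. Thus $\E_\sigma\var(A\sigma)=\frac5{12}\tr(A^{\mathsf T}A)$, which proves the inequality.

Finally, $\tr(A^{\mathsf T}A)\ge3$, with equality only if $A$ is orthogonal. The last term vanishes only if $u$ is constant.
\end{proof}

\section{A lower bound for all coverings of space}
\label{sec:global}

The bound $\tau$ would be attained if all Delaunay cells were regular tetrahedra of the largest possible size. Let $T_0$ be a regular tetrahedron inscribed in the unit sphere. Its volume and its solid angle at a vertex are
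\[
V_0=\frac8{9\sqrt3},\qquad\omega_0=3\arccos\frac13-\pi=0.551285\ldots,
\]
and $\tau=4\omega_0/(3V_0)$. The number of such tetrahedra around a vertex would have to be
\[
N:=4\pi/\omega_0=22.7946\ldots
\]
We quantify the loss caused by the fact that $N$ is not an integer.

\subsection{Inequalities for one tetrahedron}

Let $T$ be a tetrahedron contained in a unit ball. Write its volume as $vV_0$ and its solid angles as $w_1\omega_0,\dots,w_4\omega_0$. Put $y_i:=w_i/v$. A bar denotes the average over the four vertices.

\begin{lemma}
\label{lem:tetra}
We have $v\le1$, and
\begin{align}
\frac14\sum_iy_i^{-2/3}&\le1,\label{eq:power}\\
\min(v,1-v)&\le40\,(\bar w-v).\label{eq:shape}
\end{align}
\end{lemma}

\begin{proof}
Take the vertices of $T_0$ to be the points $\frac1{\sqrt3}(\pm1,\pm1,\pm1)$ with an odd number of minus signs. After a translation, $T=AT_0$ for a linear map $A$. Put $s:=\frac13\tr(A^{\mathsf T}A)$. This is the value of $\var$ on the vertices of $T$, so $s\le1$ by \eqref{eq:rad}. Hence $v=|\det A|\le s^{3/2}\le1$.

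Let $C_i\subset S^2$ be the set of directions pointing from the $i$-th vertex of $T_0$ into $T_0$. The map $u\mapsto Au/|Au|$ of the sphere has Jacobian $|\det A|\,|Au|^{-3}$. Therefore $y_i$ is the mean of $|Au|^{-3}$ over $C_i$. By Jensen's inequality, $y_i^{-2/3}$ is at most the mean of $|Au|^2$ over $C_i$.

Let $\E$ denote the mean over $C_1\cup\dots\cup C_4$. It is invariant under permutations of the coordinates and under sign changes of two coordinates. In particular $\E|Au|^2=s\le1$, which proves \eqref{eq:power}.

For \eqref{eq:shape} we need the moment $\mu:=\E\,u_1^2u_2^2$. Consider
\begin{align*}
P(u)&:=(u_1+u_2+u_3)(u_2+u_3-u_1)(u_1+u_3-u_2)(u_1+u_2-u_3)\\
&\phantom{:}=4(u_1^2u_2^2+u_1^2u_3^2+u_2^2u_3^2)-|u|^4 .
\end{align*}
One of the $C_i$ is the spherical triangle on which the last three factors are nonnegative. The polynomial $P+\frac15|u|^4$ is harmonic, so its restriction to the sphere has Laplace eigenvalue $-20$. On the side $u_3=u_1+u_2$ of the triangle, its inward normal derivative is
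\[
8\sqrt3\,u_1u_2u_3=\tfrac{4\sqrt2}3\cos3\theta,\qquad|\theta|\le\tfrac\pi6,
\]
where $\theta$ is arc length from the midpoint of the side. By the divergence theorem, the integral of $P+\frac15$ over the triangle is $\frac3{20}\cdot\frac{4\sqrt2}3\cdot\frac23=\frac{2\sqrt2}{15}$. Since $\E P=12\mu-1$, we get
\[
3\mu=\frac15+\frac{\sqrt2}{30\,\omega_0}=0.2855\ldots
\]

Write $A^{\mathsf T}A=s(I+H)$, so that $\tr H=0$, and let $h:=\tr(H^2)$. The quantity $x:=1+\langle Hu,u\rangle$ lies in $(0,3)$ and has mean $1$. Using $\E\,u_1^4=\frac13-2\mu$, we find
\[
\E(x-1)^2=\Big(\frac13-3\mu\Big)\sum_iH_{ii}^2+2\mu\sum_{i\ne j}H_{ij}^2\ge0.047\,h .
\]
The second derivative of $x^{-3/2}$ is decreasing. Hence so is the quotient
\[
\frac{x^{-3/2}-1+\frac32(x-1)}{(x-1)^2},
\]
whose value at $x=3$ exceeds $0.54$. As $0.54\cdot0.047>\frac1{40}$, we obtain
\begin{equation}
\label{eq:ybar}
\bar y=s^{-3/2}\,\E\,x^{-3/2}\ge s^{-3/2}\Big(1+\frac h{40}\Big).
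\end{equation}

After division by $v$, inequality \eqref{eq:shape} reads $\min(1,\frac1v-1)\le40(\bar y-1)$. For $h\ge1$ this is immediate from \eqref{eq:ybar}. For $h<1$ we use
\[
\det(I+H)=1-\frac h2+\det H\ge1-\frac h2-\Big(\frac h3\Big)^{3/2}\ge1-0.7h\ge(1+h)^{-2}.
\]
The last inequality holds at $h=0$ and at $h=1$, and in between by convexity. Thus
\[
\frac1v-1\le s^{-3/2}(1+h)-1\le40\Big(s^{-3/2}\Big(1+\frac h{40}\Big)-1\Big)\le40(\bar y-1).
\qedhere
\]
\end{proof}

Now let $\gamma:=2N/45$, so that $1<\gamma<1.0131$, and put $\psi_i:=\dist(w_i,\gamma\Z)$.

\begin{lemma}
\label{lem:corner}
We have $\ 0.03\,\bar\psi\le2.22\,(\bar w-v)+0.000431\,v$.
\end{lemma}

\begin{proof}
Let $t=\pm0.03$ and $z>0$. The weighted inequality of arithmetic and geometric means gives
\[
\tfrac25(1-t)z+\tfrac35z^{-2/3}\ge(1-t)^{2/5}.
\]
By Taylor's theorem,
\[
\tfrac52(1-t)^{2/5}\ge\tfrac52-t-0.3\,t^2\cdot0.97^{-8/5}\ge\tfrac52-t-0.0002835 .
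\]
Combining these for both signs of $t$, we get
\[
0.03\,|z-1|\le z+\tfrac32z^{-2/3}-\tfrac52+0.0002835 .
\]
Put $z=y_i/\gamma$, multiply by $\gamma$, average over $i$, and use \eqref{eq:power}:
\begin{align*}
\frac{0.03}4\sum_i|y_i-\gamma|
&\le\bar y-1+\big(1-\tfrac52\gamma+\tfrac32\gamma^{5/3}\big)+0.0002835\,\gamma\\
&\le\bar y-1+\tfrac56(\gamma-1)^2+0.0002835\,\gamma\\
&\le\bar y-1+0.000431 .
\end{align*}
On the other hand, by \eqref{eq:shape},
\[
\psi_i\le|w_i-\gamma v|+\gamma\dist(v,\Z)\le v\,|y_i-\gamma|+40\gamma\,(\bar w-v).
\]
The claim follows, since $v(\bar y-1)=\bar w-v\ge0$ and $1+1.2\gamma<2.22$.
\end{proof}

\subsection{The bound on density}

\begin{theorem}
\label{thm:global}
Every $X\subset\R^3$ satisfies $\Theta(X)\ge1.0001\,\tau>1.4324$.
\end{theorem}

\begin{proof}
We may assume that $R(X)=1$ and $\delta(X)<\infty$. Refine the Delaunay subdivision of $X$ to a triangulation without adding vertices. Each tetrahedron lies in a unit ball.

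At each point of $X$, the values $w_i$ of the incident corners add up to $N$. By the triangle inequality, their values $\psi_i$ add up to at least
\[
\dist(N,\gamma\Z)=\gamma/2=N/45 .
\]

Let $\nu(r):=\#(X\cap B(r))$, and consider the tetrahedra with a vertex in $B(r)$. They cover $B(r-2)$, and all their vertices lie in $B(r+2)$. Summing four times the inequality of Lemma~\ref{lem:corner} over them gives
\[
\frac N{1500}\,\nu(r)+(2.22-0.000431)\,\frac{4\vol B(r-2)}{V_0}\le2.22\,N\,\nu(r+2).
\]
Divide by $N\vol B(r)$ and take lower limits:
\[
\Big(2.22-\frac1{1500}\Big)\,\delta(X)\ge(2.22-0.000431)\,\frac4{NV_0}.
\]
Since $\frac{4\pi}3\cdot\frac4{NV_0}=\tau$, we conclude that
\[
\Theta(X)\ge\frac{2.22-0.000431}{2.22-1/1500}\;\tau>1.0001\,\tau .
\qedhere
\]
\end{proof}

Theorem~\ref{thm:global} closes less than one percent of the gap in Conjecture~\ref{conj:bcc}. It uses only the angle sums at vertices. We expect that a substantially better bound would also need the way in which tetrahedra fit around edges.

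On the local side, the case of lattices that are not generic remains. A non-simplicial Delaunay cell can break up differently at different places of a deformed set, and then \eqref{eq:small} need not hold for any one periodic triangulation. We do not know whether the conclusion of Theorem~\ref{thm:main}(a) holds for every lattice that is locally optimal among lattices.

\end{document}
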